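\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\bu}{\mathbf u}
\newcommand{\br}{\mathbf r}
\newcommand{\dv}{\operatorname{div}}

\title{Self-similar Euler flows after implosion:\\ existence for all power-law data and uniqueness of the reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a global self-similar entropy solution of the full compressible Euler equations for every radial power-law datum with positive pressure and locally finite mass and energy. The dimension $n\ge2$, the adiabatic exponent $\ga>1$, the similarity exponents and the Mach number are otherwise arbitrary. Every self-similar implosion that ends in such a state can therefore be continued past collapse. For the smooth isentropic implosions of Merle, Rapha\"el, Rodnianski and Szeftel and their successors, in dimensions two and three, we also prove that the continuation is unique among radial self-similar entropy solutions, is regular at the centre, and contains at most one shock.
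\end{abstract}

\tableofcontents

\section{Introduction}

In an implosion, a gas flows towards a point and its density or pressure becomes infinite there in finite time. The oldest examples are the converging shock of Guderley \cite{Gud} and the collapsing cavity of Hunter \cite{Hun}; see Lazarus \cite{Laz}. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} showed that a $C^\infty$ flow can also implode, and further smooth profiles were found in \cite{BCG,SWWZ,CSV}. These flows are self-similar, so the state that they leave at the moment of collapse is an exact power of the radius. What happens next is a Cauchy problem with large and usually unbounded data. Jang, Liu and Schrecker \cite{JLS} solved it for the data left by Guderley's shock. Here we solve it for general power-law data, and we prove uniqueness for the data left by the smooth isentropic implosions.

The Euler equations for a perfect gas in $\R^n$, $n\ge2$, are
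\begin{equation}\label{euler}
\partial_t\rho+\dv(\rho\bu)=0,\qquad
\partial_t(\rho\bu)+\dv(\rho\bu\otimes\bu)+\nabla p=0,\qquad
\partial_te+\dv((e+p)\bu)=0,
\end{equation}
where $e=\frac12\rho|\bu|^2+\frac p{\ga-1}$ and $\ga>1$. They are supplemented by the entropy inequality
\begin{equation}\label{entropy}
\partial_t(\rho S)+\dv(\rho S\bu)\ge0,\qquad S=\log(p/\rho^\ga).
\end{equation}
We write $\br$ for the position, $r=|\br|$, and $c=\sqrt{\ga p/\rho}$. All flows are radial, with $\bu=u\,\br/r$. Given $\la>0$ and $\kappa\in\R$, set $\ep=\la-1$. A flow is self-similar if
\begin{equation}\label{scaling}
(\rho,u,p)(a^\la t,ar)=(a^\kappa\rho,\ a^{-\ep}u,\ a^{\kappa-2\ep}p)(t,r)\qquad\text{for all }a>0.
\end{equation}
The corresponding data are
\begin{equation}\label{data}
(\rho,u,p)(0,r)=(\rho_*r^\kappa,\ u_*r^{-\ep},\ p_*r^{\kappa-2\ep}),\qquad \rho_*,p_*>0,\quad u_*\in\R.
\end{equation}
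Their mass and energy are locally finite exactly when
\begin{equation}\label{finite}
N:=n+\kappa>0,\qquad E:=N-2\ep>0.
\end{equation}

\begin{definition}\label{def}
A self-similar entropy solution with data \eqref{data} is a measurable radial flow on $t>0$ that satisfies \eqref{scaling} and has the following properties.
\begin{itemize}
\item[(a)] There is $r_c\ge0$ such that, at time $t=1/\la$, we have $\rho=p=0$ for $r<r_c$, while $\log\rho$, $u$, $\log p$ are locally bounded on $(r_c,\infty)$.
\item[(b)] The densities and fluxes in \eqref{euler}--\eqref{entropy} are locally integrable, and \eqref{euler}--\eqref{entropy} hold in distributions on $(0,\infty)\times\R^n$.
\item[(c)] For each $r>0$, the flow converges to \eqref{data} as $t\to0^+$.
\end{itemize}
\end{definition}

The definition allows a cavity and any number of shocks. Our first result is the following.

\begin{theorem}\label{thm:A}
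Let $n\ge2$, $\ga>1$, $\la>0$, and assume \eqref{finite}. Every datum \eqref{data} has a self-similar entropy solution. Its densities $\rho,\rho\bu,e,\rho S$ attain their initial values in $L^1_{\rm loc}(\R^n)$, and its fluxes are locally integrable up to $t=0$. For each $\la$ and all but at most one $\kappa$, the profile is analytic on $(r_c,\infty)$ outside a locally finite set of shocks and sonic points.
\end{theorem}

Any entropy solution on $t<0$ whose densities converge in $L^1_{\rm loc}$ to such a datum is thereby extended to all times.

For the second result, let $\ell=2/(\ga-1)$. By a \emph{regular isentropic implosion} we mean a locally Lipschitz solution on $t<0$ such that:
\begin{itemize}
\item \eqref{scaling} holds with $\kappa=-\ell\ep$, the density is positive, and $p/\rho^\ga$ is constant;
\item at each time there is exactly one sonic sphere $\{c=|u-r/(\la t)|\}$, and the flow is $C^1$ away from it;
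\item the flow tends to \eqref{data} as $t\to0^-$.
\end{itemize}
The $C^\infty$ profiles of \cite{MRRS,BCG,SWWZ} are of this type, and their exponents lie in the range
\begin{equation}\label{eye}
1<\la<\la_{\rm eye},\qquad
\la_{\rm eye}=1+\frac{n-\sqrt n}{\ell+\sqrt n}\ \text{ if }\ell\le n,\qquad
\la_{\rm eye}=1+\frac{n-1}{(1+\sqrt\ell)^2}\ \text{ if }\ell\ge n.
\end{equation}

\begin{theorem}\label{thm:B}
Let $n\in\{2,3\}$, $\ga>1$, and assume \eqref{eye}. The terminal datum of a regular isentropic implosion has exactly one self-similar entropy solution. This solution has no cavity, and for $t>0$ it is analytic near $r=0$ with positive density and pressure. Moreover, one of the following holds.
\begin{itemize}
\item[(S)] It has a single outgoing shock and is analytic on both sides.
\item[(C)] It is locally Lipschitz, and analytic away from a single sonic sphere.
\end{itemize}
If $n=2$, or if $\la\ge1+\frac{\ga-1}{2\ga}$, then $u_*<0$ and (S) holds.
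\end{theorem}

For $n=3$ we have $1+\frac{\ga-1}{2\ga}<\la_{\rm eye}$. The profiles of \cite{MRRS,SWWZ} come in sequences with $\la\to\la_{\rm eye}$, so all but finitely many in each sequence reflect as a shock. Alternative (C) occurs in Jenssen's three-dimensional examples \cite{Jen}, where $\la$ is close to $1$.

Earlier continuation theorems treat one family of data at a time. The paper \cite{JLS} continues the Guderley solution of \cite{JLS23} for $\ga\le3$, and proves uniqueness of the jump for $\ga\le\frac53$. Chen, Cialdea, Shkoller and Vicol \cite{CCSV} construct a unique reflected shock for the ground state of \cite{CSV} when $n=3$ and $\ga\le3+2\sqrt2$, by a partly computer-assisted argument. They point out that no continuation had been established for the implosions of \cite{MRRS}, and they expect one to exist. They also describe a construction of Shao, Wang, Wei and Zhang for the isentropic system with $\la<1$. Jenssen and Tsikkou verified the weak formulation for similarity flows in \cite{JT18}. In \cite{JT23} they continued a class of continuous implosions under a hypothesis on the phase portrait that is supported numerically. For $\la=1$, see also Zhang and Zheng \cite{ZZ}.

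Theorem~\ref{thm:A} says less about the wave pattern than these works do in their own cases, but it needs no information about the phase portrait. Theorem~\ref{thm:B} settles the case raised in \cite{CCSV}, and it excludes competitors with several shocks or a cavity. We claim neither uniqueness for the general data of Theorem~\ref{thm:A} nor uniqueness among flows that are not radial and self-similar. Stability is a separate question; see \cite{CRS} for instability of the implosions before collapse.

\subsection{The phase plane and the continuation problem}

Throughout, we use the constants
\[
m=n-1,\qquad b=2+n(\ga-1),\qquad k=(2\ep-\kappa)/\ga.
\]
By \eqref{scaling} it is enough to work at time $t=1/\la$. There we write
\[
u=rw,\qquad v=1-w,\qquad p=\rho r^2vq,\qquad x=\frac{\ga q}v=\frac{c^2}{(r-u)^2}.
\]
In the notation of \cite{JLS,Laz}, $w=-V$ and $x=C^2/(1+V)^2$. The quantity $\M=r^n\rho v$ is a multiple of the mass inside radius $r$, so $v>0$. Our independent variable $\tau$ is defined by $\M=e^{-N\tau}$, and a prime denotes $d/d\tau$. Thus $\tau$ increases inwards, from $-\infty$ at $r=\infty$ to $+\infty$ at $r=r_c$, and $r'=-vr$. Set
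\[
g=q-w,\qquad \eta=\frac{w^2}2+\frac{vq}{\ga-1},\qquad h=\eta-wq,\qquad K=\log(qv^\ga),\qquad B=2\la-bw.
\]
As we check in Proposition~\ref{prop:equiv}, the momentum and energy equations become
\begin{equation}\label{sys}
g'=(N+v)g-mvq+(N-\ep)w,\qquad h'=(N+2v)h-E\eta,
\end{equation}
and \eqref{entropy} becomes $K'\ge B$. Moreover, $h$ has the sign of the energy inside radius $r$.

The pair $(g,h)$ is continuous across shocks. It determines the state up to the sign of $\Delta=v-\ga q$, because
\begin{equation}\label{Z}
\begin{gathered}
\Delta^2=Z(g,h):=(1-\ga g)^2+2(\ga+1)\big(g-(\ga-1)h\big),\\
v=\frac{\ga(1+g)+\Delta}{\ga+1},\qquad q=\frac{1+g-\Delta}{\ga+1}.
\end{gathered}
\end{equation}
A state in the quadrant $\{v,q>0\}$ is \emph{supersonic}, \emph{sonic} or \emph{subsonic} according as $x<1$, $x=1$ or $x>1$. The Rankine--Hugoniot map $P\mapsto P^\sharp$ is the involution that fixes $(g,h)$ and reverses $\Delta$:
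\begin{equation}\label{RH}
v^\sharp=\frac{\ga-1+2x}{\ga+1}\,v,\qquad x^\sharp=\frac{2\ga-(\ga-1)x}{\ga-1+2x}.
\end{equation}

An \emph{orbit} is a measurable map from an interval into the quadrant, locally with values in a compact subset, such that $(g,h)$ is locally Lipschitz and \eqref{sys} holds a.e. It is \emph{admissible} if $\operatorname{sgn}\Delta$ is non-increasing on every interval on which $Z>0$. An \emph{arc} is an orbit on which $\Delta$ has a fixed nonzero sign. The next lemma is proved in Appendix~\ref{app:A}.

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(i)] Arcs are analytic and satisfy $K'=B$. With $y=\ep/v$ and $G=x(nw-k)-w(1+y)$, they solve
\begin{equation}\label{ode}
w'=-v\zeta,\qquad \frac{x'}x=B-(\ga+1)\zeta,\qquad\text{where }\zeta=r\partial_rw=\frac G{1-x}.
\end{equation}
\item[(ii)] An orbit is admissible if and only if $K'\ge B$ in distributions.
\item[(iii)] $h>0$ at every state with $x\le1$.
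\item[(iv)] At a sonic time of an orbit, $Z'=2(\ga+1)v^2G$ and $K'=B$. In particular, $G=0$ at every interior sonic time.
\end{itemize}
\end{lemma}

Each datum determines a supersonic \emph{outer arc} that leaves $O=\{w=x=0\}$ at $\tau=-\infty$. We label it by $z_0=u_*/(\ell c_*)$, where $c_*^2=\ga p_*/\rho_*$. A \emph{completion} of the outer arc is an admissible orbit on $\R$, with $h>0$, that agrees with it for all sufficiently negative $\tau$.

In the setting of Theorem~\ref{thm:B}, the function $G$ has two sonic zeros $P_1,P_2$, with $w_1<w_2$. There is also a unique arc $\Gamma_\infty$ that tends to $(w,x)=(k/n,\infty)$. It starts at $P_1$ and describes a regular centre. In these terms our results read as follows.

\begin{theorem}\label{thm:C}
\begin{itemize}
\item[(i)] Under the hypotheses of Theorem~\ref{thm:A}, every outer arc has a completion.
\item[(ii)] Let $n\in\{2,3\}$, $\kappa=-\ell\ep$, and assume \eqref{eye}. Suppose that an outer arc with label $\bar z_0\ge0$ tends to $P_1$. Then every outer arc with label $z_0\le\bar z_0$ has exactly one completion. It either passes through $P_1$ onto $\Gamma_\infty$, or jumps once onto $\Gamma_\infty$.
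\end{itemize}
\end{theorem}

The plan comes from \cite{JLS}: continue the flow smoothly through $O$, and then place the shock by following the jump locus of this smooth flow between two opposite behaviours. In \cite{JLS} the locus is shown to cross one particular curve, which requires control of both curves. We use only the two behaviours. If the shock is placed too far out, the enclosed energy runs out before the enclosed mass does. If it is placed too far in, the orbit ends on the sonic line.

Section~\ref{sec:origin} shows that an orbit which avoids both failures is a solution, whatever it does near the centre. Section~\ref{sec:global} finds such an orbit by adding a viscosity to \eqref{sys} and shooting. This combines Wa\.zewski's principle \cite{Waz} with viscous approximation of self-similar problems in the spirit of Dafermos \cite{Daf73} and Slemrod \cite{Sle}. Sections~\ref{sec:barrier} and~\ref{sec:jump} prove uniqueness. There the relative energy method of Dafermos \cite{Daf79} and DiPerna \cite{DiP} turns a shock-free flow into a curve that no completion can cross.

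\section{Continuation through the origin}\label{sec:origin}

We first construct the outer arc. Put $\xi=t/r^\la$ and $(\rho,u,p)=(r^\kappa Y_1,r^{-\ep}Y_2,r^{\kappa-2\ep}Y_3)(\xi)$. For smooth flows, \eqref{euler} takes the form
\[
(I-\la\xi\,\mathbb A(Y))\frac{dY}{d\xi}=\mathbb F(Y),
\]
with $\mathbb A$ and $\mathbb F$ analytic for $Y_1>0$. This system is regular at $\xi=0$. It therefore has a unique local solution with $Y(0)=(\rho_*,u_*,p_*)$, which we call the \emph{outer flow}. Since $w=\la\xi Y_2$ and $vq=\la^2\xi^2Y_3/Y_1$, its trajectory leaves $O$. This trajectory, continued for as long as it is supersonic, is the outer arc.

The following estimate is the only point of the existence proof that uses $n\ge2$.

\begin{lemma}\label{lem:apriori}
Let an admissible orbit be defined on $[0,T)$, where $T\le\infty$. There is a constant $C$, depending only on the parameters and the initial state, such that
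\[
\int_0^\tau v+\log(1+q+v)+|K|\le C(1+\tau)\qquad\text{for }0\le\tau<T.
\]
\end{lemma}

\begin{proof}
Let $s=q+v=1+g$ and $I(\tau)=\int_0^\tau v$. Since $|w|\le1+s$, the first equation of \eqref{sys} gives $s'\le(v+C)(1+s)$. Hence
\[
\log(1+s)\le I+C(1+\tau).
\]
On the other hand, $K'\ge2\la-b+bv$ and $K\le(\ga+1)\log(1+s)$. Therefore
\[
bI-C(1+\tau)\le K\le(\ga+1)I+C(1+\tau).
\]
As $b-(\ga+1)=m(\ga-1)>0$, this bounds $I$. The other two bounds follow.
\end{proof}

\begin{proposition}\label{prop:equiv}
Assume \eqref{finite}. Self-similar entropy solutions with data \eqref{data} correspond bijectively to completions of the outer arc. Each such solution equals the outer flow for small $\xi$, and attains its data as stated in Theorem~\ref{thm:A}.
\end{proposition}

\begin{proof}
If $\phi(a^\la t,a\br)=a^{j-n}\phi(t,\br)$, then $\la t\,\partial_t\phi=j\phi-\dv(\br\phi)$. We have $j=N$, $N-\ep$, $E$ for mass, momentum and energy. At $t=1/\la$, the mass and energy equations on $\R^n$ are therefore equivalent to
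\begin{equation}\label{integrals}
\M=N\int_0^r\rho\,\varrho^m\,d\varrho,\qquad \mathcal E:=\M r^2h=E\int_0^re\,\varrho^m\,d\varrho.
\end{equation}
On $r>0$, the momentum equation and the entropy inequality read
\begin{equation}\label{momS}
\partial_r(\M rg)=r^m\Big(\frac{mp}r-(N-\ep)\rho u\Big),\qquad \partial_r(\M S)\le(NS+j_S)\rho r^m,
\end{equation}
where $j_S=(1-\ga)\kappa-2\ep$. Note also that
\begin{equation}\label{S}
S=K-(\ga-1)\log\M+b\log r.
\end{equation}

\underline{From solutions to orbits.} By \eqref{integrals} and Definition~\ref{def}(a), the functions $v,q$ are locally bounded above and away from zero on $(r_c,\infty)$, and $h>0$. The variable $\tau$ ranges over $\R$, with $r'=-vr$. In this variable \eqref{integrals}--\eqref{momS} give \eqref{sys} and $S'+j_S\ge0$. By \eqref{S}, $S'+j_S=K'-B$, so the orbit is admissible. By Definition~\ref{def}(c) it tends to $O$ as $\tau\to-\infty$. It is thus an arc near $-\infty$, and the solution equals the outer flow there.

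\underline{From orbits to solutions.} Given a completion, extend $r$ and $\M$ from the outer flow by $r'=-vr$ and $\M'=-N\M$. Let $r_c=\lim_{\tau\to\infty}r$. Define the flow by $\rho=\M/(r^nv)$, $u=rw$, $p=\rho r^2vq$ for $r>r_c$, and by zero for $r<r_c$. The equations hold for $r>r_c$, so it remains to examine $r=r_c$.

\emph{Mass and energy.} Clearly $\M\to0$. Since $-w<v$, we have $h\le\eta+vq\le\ga\eta$. Hence
\[
\mathcal E'=-E\M r^2\eta\le-(E/\ga)\mathcal E,
\]
and $\mathcal E\to0$. This proves \eqref{integrals}, and in particular $\rho,e\in L^1_{\rm loc}$. The energy flux is locally integrable because $r^m(e+p)u=r^ne-\mathcal E$.

\emph{Momentum.} If $r_c=0$, it suffices by symmetry to test against radial vector fields. These are $O(r)$, so they can be cut off at the origin, the flux being locally integrable. If $r_c>0$, then $\int^\infty v\,d\tau<\infty$, so $v\to0$ along a sequence. Along it $h>0$ forces $q\le\frac12+o(1)$, and so $\M rg\to0$. The right side of the first relation in \eqref{momS} is integrable, so this relation holds across $r_c$.

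\emph{Entropy.} Lemma~\ref{lem:apriori} and \eqref{S} give $|S|\le C(1+\tau)$ for $\tau\ge0$. Thus $\rho S^2\in L^1_{\rm loc}$ and $\M S\to0$. Since $\rho|uS|\le\rho u^2+\rho S^2$, the entropy flux is locally integrable, and \eqref{entropy} holds across $r_c$.

\emph{Initial data.} Choose $R$ so that the flow equals the outer flow, and is dominated by multiples of the powers in \eqref{data}, for $r\ge Rt^{1/\la}$. By scaling, the integrals of $\rho(1+S^2)$ and of $e$ over $r<Rt^{1/\la}$ are $O(t^{N/\la}\log^2t)$ and $O(t^{E/\la})$. This gives convergence in $L^1_{\rm loc}$. Finally, the integral of $(e+p)|u|$ over the unit ball is $O((1+t^{(E-\ep)/\la})|\log t|)$, and $(E-\ep)/\la>-1$.
\end{proof}

\section{Global extension}\label{sec:global}

In this section we construct an admissible orbit with $h\ge0$ on an arbitrarily long interval. Along the outer arc, $(g,h)\to(0,0)$ as $\tau\to-\infty$, so the next proposition applies to its early points.

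\begin{proposition}\label{prop:shoot}
Let $P_0$ be a supersonic state whose values $(g_0,h_0)$ are sufficiently small. For every $L\ge1$ there is an admissible orbit on $[0,L)$, with $h\ge0$, that starts at $P_0$ or at $P_0^\sharp$.
\end{proposition}

\begin{proof}
\underline{Step 1: regularisation.} By Lemma~\ref{lem:apriori}, every admissible orbit that starts at $P_0$ or $P_0^\sharp$ stays, up to time $L$, in a compact set
\[
\mathcal K=\{q+v\le C_L,\ K\ge-C_L\}.
\]
Jumps from supersonic to subsonic states preserve $q+v$ and increase $K$, so they map $\mathcal K$ into itself.

Regard $(g,h,\Delta)$ as independent variables, and define $v,q$ by the last two formulas in \eqref{Z}. Let $X(g,h,\Delta)$ be the right side of \eqref{sys}. Choose a smooth cutoff $0\le\psi\le1$ that is compactly supported in $\{v,q>0\}$ and equals $1$ near the triples coming from $\mathcal K$. Put
\[
\tilde X=\psi X+(1-\psi)(0,-1).
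\]
This field is smooth and bounded. Its second component is negative on $\{h=0\}$, because $E\eta>0$. For $\delta>0$ we solve
\begin{equation}\label{visc}
(g,h)'=\tilde X(g,h,\Delta),\qquad \delta\Delta'=\Delta^2-Z(g,h),\qquad (g,h,\Delta)(0)=(g_0,h_0,a).
\end{equation}
Up to time $L$, the pair $(g,h)$ stays in a ball that does not depend on $\delta$ or $a$. Fix $R>0$ with $R^2>Z$ on this ball. Then $\Delta'>0$ when $\Delta=\pm R$.

\underline{Step 2: shooting.} Let $\Delta_0=\sqrt{Z(g_0,h_0)}$ and $a\in[-\Delta_0,R]$. The solution can leave the region $\{h>0,\ |\Delta|<R\}$ only through $h=0$ or $\Delta=R$, and both exits are transversal. Define two sets of parameters:
\begin{itemize}
\item $a\in I_h$ if the first exit occurs before time $L$, at a point with $h=0$ and $\Delta<R$;
\item $a\in I_\Delta$ if it occurs before time $L$, at a point with $h>0$ and $\Delta=R$.
\end{itemize}
These sets are disjoint and relatively open, and $R\in I_\Delta$.

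We claim that $-\Delta_0\in I_h$. The triple $(0,0,-1)$ corresponds to the strong shock state $v=\frac{\ga-1}{\ga+1}$, $q=\frac2{\ga+1}$. Consider the box $|g|,|h|\le\theta^2$, $|\Delta+1|\le\theta$, for small fixed $\theta$. On it we have $|\tilde X|\le C$ and $h'\le-1/C$, with $C$ independent of $L$ and $\psi$. Since $Z=1+O(\theta^2)$ there, the flow points inwards on the faces $\Delta=-1\pm\theta$. If $|g_0|+h_0$ is small enough, the solution thus reaches $h=0$ inside the box, within time $Ch_0<1$. This proves the claim.

By connectedness, some $a_\delta$ lies in neither set. For the corresponding solution there is $T_\delta\le L$ such that $h_\delta>0$ and $|\Delta_\delta|<R$ on $[0,T_\delta)$, and
\begin{equation}\label{alt}
\text{either}\quad T_\delta=L\qquad\text{or}\quad (h_\delta,\Delta_\delta)(T_\delta)=(0,R).
\end{equation}

\underline{Step 3: the limit.} Along a sequence $\delta\to0$, we have $T_\delta\to T>0$, and the uniformly Lipschitz pairs $(g_\delta,h_\delta)$ converge uniformly to some $(g,h)$. With $Z_\delta=Z(g_\delta,h_\delta)$, integration by parts gives
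\[
\int_0^{T_\delta}(\Delta_\delta^2-Z_\delta)^2
=\delta\Big[\tfrac13\Delta_\delta^3-Z_\delta\Delta_\delta\Big]_0^{T_\delta}+\delta\int_0^{T_\delta}Z_\delta'\Delta_\delta=O(\delta).
\]
Hence $Z\ge0$, and $|\Delta_\delta|\to\sqrt Z$ a.e. along a subsequence.

While $Z_\delta>0$, we have $\Delta_\delta'<0$ at every zero of $\Delta_\delta$. So on a compact interval where $Z>0$, and for small $\delta$, the sign of $\Delta_\delta$ changes at most once, from $+$ to $-$. A diagonal argument makes these switching times converge. Thus $\Delta_\delta\to\Delta$ a.e., where $\Delta^2=Z$ and $\operatorname{sgn}\Delta$ is non-increasing on each interval on which $Z>0$. In the limit $(g,h)'=\tilde X(g,h,\Delta)$.

Next we remove the cutoff. The limit has one-sided limits at every time, and it starts at $P_0$ or $P_0^\sharp$. Suppose that it lies in $\mathcal K$ before some time $T'<T$. Its right limit at $T'$ is its left limit or the jump of that state, so it lies in $\mathcal K$. Hence $\tilde X=X$ for a short time after $T'$. The limit is an admissible orbit up to that later time, and so it remains in $\mathcal K$. It follows that the limit is an admissible orbit in $\mathcal K$ on all of $[0,T)$.

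Finally, suppose that the second case of \eqref{alt} occurs along a subsequence. Then $h(T)=0$. By Lemma~\ref{lem:basic}(iii) and the compactness of $\mathcal K$, the function $\Delta$ is negative and bounded away from zero near $T$. For small $\delta$ we then have $\Delta_\delta<0$ at some time near $T$, and $Z_\delta>0$ from that time until $T_\delta$. This forces $\Delta_\delta(T_\delta)<0$, a contradiction. Therefore $T=L$.
\end{proof}

\section{Outer arcs that reach the sonic point}\label{sec:barrier}

In this section and the next, $n\in\{2,3\}$, $\kappa=-\ell\ep$, and \eqref{eye} holds. Then $k=\ell\ep$ and $j_S=0$. We write $w_*=2\la/b$, so that $B=b(w_*-w)$.

Appendix~\ref{app:B} proves the following facts. On the sonic line, $G=(m-y)w-k$ is positive for $w_1<w<w_2$ and negative outside $[w_1,w_2]$. With $v_i=1-w_i$ and $z_i=w_i/(\ell v_i)$,
\begin{gather}
\ep=mv_1v_2=\Phi(z_1),\qquad \Phi(z):=\frac{mz}{(1+z)(1+\ell z)},\qquad z_1z_2=\frac1\ell,\qquad z_1<\min\Big\{\frac1{\sqrt n},\frac1{\sqrt\ell}\Big\},\label{Q1}\\
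\ep<mv_2<\sqrt n-1<\frac34,\qquad E>1,\qquad \frac kn<w_1<w_*<\frac2{\ga+1}.\label{Q2}
\end{gather}
In particular $0<y<\frac34$ for $w\le w_1$, and $(\ga+1)\la<b$.

Multiply the field \eqref{ode} by $1-x$. At $P_1$, its linearisation in $(w,x)$ is $-J$, where
\[
J=\begin{pmatrix}vG_w&vG_x\\(\ga+1)G_w&B+(\ga+1)G_x\end{pmatrix},\qquad G_w=m\Big(1-\frac{v_2}{v_1}\Big),\qquad G_x=nw_1-k.
\]
All entries of $J$ are positive, and $\det J=vG_wB>0$. Thus $P_1$ is a sink with distinct real eigenvalues, and neither eigenvector is tangent to the sonic line. Under the linearised flow, the slope $\vartheta=(w_1-w)/(1-x)$ changes at the rate
\[
Q(\vartheta)=J_{21}\vartheta^2+(J_{22}-J_{11})\vartheta-J_{12}.
\]
This quadratic has one negative and one positive root.

\begin{lemma}\label{lem:node}
No subsonic arc tends to $P_1$ as $\tau$ increases. If an arc tends to $P_1$ in either direction, it does so at a finite time $\tau_1$. Moreover, $\zeta$ stays bounded, $1-x=O(|\tau-\tau_1|)$, and $\vartheta$ tends to a root of $Q$.
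\end{lemma}

\begin{proof}
Multiplication by $1-x$ reverses time on subsonic arcs, which gives the first claim. A trajectory that converges to the sink is tangent to an eigenvector. This gives the limit of $\vartheta$, and bounds $\zeta$ and $x'$. The time is finite because $K$ converges while $K'\to B(w_1)>0$.
\end{proof}

\subsection{Bounds on the compression}

Let $\alpha=\partial_ru=w+\zeta$ and $d=\dv\bu=nw+\zeta$. The formula for $\zeta$ can be written in the two forms
\begin{equation}\label{ad}
\alpha+yw=x(d-k),\qquad (1-x)(d-k)=(m-y)w-k.
\end{equation}
Differentiate the first, using $(yw)'=-y\zeta$ and $d'=\alpha'-mv\zeta$. We obtain
\begin{equation}\label{riccati}
(1-x)\alpha'=(\alpha+yw)\frac{x'}x+(y-mvx)\zeta,\qquad
(1-x)d'=(\alpha+yw)\frac{x'}x+(y-mv)\zeta,
\end{equation}
where, by \eqref{ode}, $x'/x=2-2\alpha+(\ga-1)(k-d)$.

\begin{lemma}\label{lem:expand}
Suppose that an outer arc tends to $P_1$. Then $\sup w<\min\{w_*,w_2\}$ on it. At its points with $0\le w\le w_1$ we have $\alpha>-\frac12$ and $d>-\frac\ell7$. At all of its points with $w\ge0$,
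\begin{equation}\label{expand}
E+2\alpha>0,\qquad E+(\ga-1)d>0.
\end{equation}
\end{lemma}

\begin{proof}
If $w$ exceeds $w_1$, it has an interior maximum, at which $G=0$. There $nw>k$, so $G(w,1)>0$ and hence $w<w_2$. Also
\[
0\ge w''=-\frac{v(nw-k)xB}{1-x},
\]
so $B\ge0$. Equality would make the point an equilibrium. Thus $w<w_*$.

\underline{The range $0\le w\le w_1$.} Here \eqref{ad} gives $d\le k$ and $\alpha+yw\le0$. Suppose that $a=-\alpha\ge\frac12$. Since $m\le2$, \eqref{riccati} yields
\begin{align*}
-(1-x)\alpha'&\ge(a-yw)(2+2a)-(2v-y)(a+w)\\
&=2a^2+a(2w+y-2yw)-2vw-yw\\
&\ge2w^2-w+\tfrac12+y\big(\tfrac12-2w\big).
\end{align*}
The last expression is affine in $y$. It is a positive definite quadratic in $w$ both for $y=0$ and for $y=\frac34$. So it is bounded below by a positive constant.

Suppose instead that $D=-d\ge\ell/7$, and put $\mu=m-y>0$. We have $\mu\le2-\ep$ and $\mu w\le\ell\ep$. By \eqref{riccati},
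\begin{align*}
-(1-x)d'&=(D+\mu w)\big(2\la+2mw+(\ga+1)D\big)-(\mu-mw)(D+nw)\\
&\ge(\ga+1)D^2+(2\la-\mu)D+(2\la-n)\mu w\\
&\ge2D^2+\ell\Big[\tfrac2{49}+\tfrac37\ep-\ep(1-2\ep)_+\Big]\ge2D^2.
\end{align*}
In the last step we used that the bracket equals $2(\ep-\frac17)^2$ when $\ep\le\frac12$.

In either case the assumed inequality persists, and $w$ increases, for as long as $w\le w_1$. At a supersonic point with $w=w_1$, however, $d=k>0$ and
\[
\alpha=-mv_2w_1>-2v_1w_1\ge-\tfrac12.
\]
So the arc stays in $0\le w<w_1$ until it reaches $P_1$. By Lemma~\ref{lem:node}, $\int^{\tau_1}d\tau/(1-x)=\infty$. Hence $\alpha$ or $d$ tends to $-\infty$, which contradicts the boundedness of $\zeta$. This proves both lower bounds. As $E>1$, they imply \eqref{expand} in this range.

\underline{The range $w_1<w<\min\{w_*,w_2\}$.} Now $k\le(m-y)w$, so \eqref{ad} gives $d\ge k>0$ and $\alpha\ge-yw$. The inequality $w<w_*$ is equivalent to $nwy<k(1+y)$. Hence $ny<(m-y)(1+y)$, that is, $y^2+2y<m$. In particular $y<1$ and $2y<m$. Therefore
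\[
E=n-k-2yv\ge1+yw+(m-2y)v>2yw\ge-2\alpha.\qedhere
\]
\end{proof}

\subsection{Reversal of the terminal velocity}

The time reversal of an implosion has an outer arc that reaches $P_1$. The datum that we must continue has the opposite label. To compare the two arcs, we use the coordinates
\[
\chi=\sqrt x,\qquad z=\frac u{\ell c}=\frac w{\ell v\chi},\qquad\text{so that}\quad \frac1v=1+\ell z\chi.
\]
Define
\[
f=y-(m-y)z\chi,\qquad \N=y(1-z^2)+mz(z-\chi),\qquad \D=1-\chi^2+f+\ell\chi^2v\N.
\]
By \eqref{ad}, $(1-x)(k-d)=\ell vf$. With $\sigma=v\chi$, the system \eqref{ode} becomes
\begin{equation}\label{chiz}
(1-x)\chi'=\chi\D,\qquad (1-x)z'=\chi v\N,\qquad (1-x)\sigma'=\sigma v(1-x+f).
\end{equation}
Outer arcs are thus the trajectories of the field $(\D,v\N)$ that start at $(\chi,z)=(0,z_0)$. The field is regular there, with $\D=\la$. Since $\N>0$ on $z=0$, an arc with $z_0\ge0$ has $w>0$ throughout.

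The barrier in the next lemma is a variant of the parabolic barriers of \cite{JLS}.

\begin{lemma}\label{lem:inflow}
Suppose that $n=2$ or $\ep\ge1/(\ell+2)$. Then every outer arc that tends to $P_1$ has $z_0>0$.
\end{lemma}

\begin{proof}
We first show that $c_0:=\la z_1-\ep>0$. Otherwise, \eqref{Q1} gives $(1+z_1)(1+\ell z_1)\le m(1-z_1)$. This is impossible for $m=1$. For $m=2$ it implies $z_1<1/(\ell+3)$. Since $\Phi$ increases on $(0,\ell^{-1/2})$, we would get
\[
\ep<\Phi\Big(\frac1{\ell+3}\Big)=\frac{2(\ell+3)}{(\ell+4)(2\ell+3)}\le\frac1{\ell+2},
\]
contrary to the hypothesis.

On the line $z=z_1\chi$, we compute
\begin{align*}
\frac{z_1\D-v\N}v={}&z_1(1+\ell z_1x)\big[\la-x+\ep(z_1+\ell+\ell z_1)x\big]-mz_1^2x(1+\ell x)\\
&-\ep(1+\ell z_1x)(1-z_1^2x)+mz_1(1-z_1)x.
\end{align*}
This quadratic in $x$ vanishes at $P_1$. It therefore equals $(1-x)(c_0+c_1x)$, where
\[
c_1=\ell z_1^2\big[n-k(1+z_1)-2\ep z_1\big].
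\]
We have $k(1+z_1)=mw_1<m$ and $2\ep z_1<2(1-n^{-1/2})<1$, so $c_1>0$. Thus, on the line,
\begin{equation}\label{cross}
(z-z_1\chi)'=-\chi v(c_0+c_1x)<0.
\end{equation}
An arc with $z_0\le0$ starts below the line; when $z_0=0$, this is because its initial slope is $\ep/\la<z_1$. By \eqref{cross} it stays below.

In the $(w,x)$-plane, the line reaches $P_1$ with slope $\vartheta=w_1v_1>0$, and points below it have larger $\vartheta$. The right side of \eqref{cross} has a negative limit at $P_1$, so $Q(w_1v_1)>0$. Hence $w_1v_1$ exceeds both roots of $Q$. By Lemma~\ref{lem:node}, every supersonic arc that tends to $P_1$ eventually lies above the line. So an arc with $z_0\le0$ cannot tend to $P_1$.
\end{proof}

\begin{lemma}\label{lem:reverse}
If the outer arc with label $z_0<0$ tends to $P_1$, then so does the outer arc with label $-z_0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:inflow}, $n=3$ and $\ep<1/(\ell+2)<\frac12$.

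\underline{Step 1: $|z_0|<\frac15$.} The arc crosses $z=0$ exactly once. There $\sigma^2=x$ and $d=-kx/(1-x)$. Lemma~\ref{lem:expand} therefore shows that the crossing has $\sigma<\sigma_0:=(1+7\ep)^{-1/2}$.

Before the crossing, $v\ge1$ and $\sigma$ increases. Write $a=-z$. At points with $0\le a\le1$ and $\sigma\le\sigma_0$, \eqref{chiz} gives
\[
\frac{dz}{d\sigma}=\frac{\N}{v(1-x+f)}\le\frac{\ep(1-a^2)+2a^2+2a\sigma}{1-\sigma^2+\ep+(2-\ep)a\sigma}.
\]
Put
\[
\beta=\frac\ep{1-\sigma_0^2+\ep}=\frac{1+7\ep}{8+7\ep}<\frac12,
\]
and consider the line $a=\beta(\sigma_0-\sigma)$ for $0\le\sigma<\sigma_0$. On it, $\beta$ times the last denominator, minus the last numerator, equals
\[
a\Big[(\sigma_0-\sigma)\big(1-(2-\ep)\beta\big)+(2-\ep)\beta\sigma\Big]>0.
\]
So $dz/d\sigma<\beta$ on the line, and arcs can only cross it downwards. Our arc is above the line when $z=0$, and hence at all earlier times. Therefore
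\[
|z_0|\le\beta\sigma_0=\frac{\sqrt{1+7\ep}}{(1+7\ep)+7}\le\frac1{2\sqrt7}<\frac15.
\]

\underline{Step 2: a trapping region.} Consider the segment $z=(1+2\chi)/5$, $0\le\chi\le\frac89$. On it $z\chi<\frac12$, so $y=\ep(1+\ell z\chi)<\frac12$. We have $\N>0$ at its left end, and $\N=(56y-30)/81<0$ at its right end. Let $(\chi_b,z_b)$ be the first zero of $\N$ on the segment. Then $z_b<\frac59$.

For $\chi\le\chi_b$ we have $\N\ge0$ and $v\le1$ on the segment. Hence
\[
\tfrac25\D-v\N\ge\tfrac25(1-\chi^2+f)-\N=\tfrac2{25}(1-\chi)\big[4+3\chi-y(7+4\chi)\big]>0.
\]
On the horizontal line $z=z_b$ we have $\partial_\chi\N=z(k(1-z^2)-2)<0$, so $\N<0$ for $\chi>\chi_b$. It follows that the arc with label $-z_0$ can leave the convex region
\[
0\le\chi\le1,\qquad 0\le z\le\min\{(1+2\chi)/5,\ z_b\}
\]
only through $\chi=1$.

The given arc separates it from the part $z<z_1$ of that side. On the part $z_1<z\le z_b$ we have $\D=(1+\ell)vf<0$, because $z_2>1$, so the field points inwards. An equilibrium with $0<\chi<1$ satisfies $w=w_*$ and $G=0$, which give $z=1/\sqrt3>\frac59$. Thus the sink $P_1$ is the only equilibrium in the region. By the Poincar\'e--Bendixson theorem, the arc tends to $P_1$.
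\end{proof}

\section{The jump locus and uniqueness of the reflection}\label{sec:jump}

We first describe the subsonic region, where $w'=vG/(x-1)$ has the sign of $G$. Let
\[
\mathcal A=\{x>1,\ w<w_1,\ G<0\},\qquad \mathcal B=\{x\ge1,\ w\ge w_2,\ G\le0\}.
\]
For $w\le k/n$ we have $G\le G(w,1)<0$, while for $w>k/n$ the function $G$ increases with $x$. So a subsonic point with $G\le0$ has $w<w_1$ or lies in $\mathcal B$. At a subsonic zero of $G$ with $w<w_1$, we have $G'=(nw-k)xB>0$. Consequently,
\begin{equation}\label{noentry}
\text{a subsonic arc cannot enter $\mathcal A$, and outside $\mathcal A\cup\mathcal B$ it has $w'\ge0$.}
\end{equation}
On $\mathcal B$ we have $xv\le w(\la-w)/(nw-k)$. The right side decreases in $w$ and equals $v_2$ at $w_2$. By \eqref{RH},
\begin{equation}\label{Bsharp}
v^\sharp\le v_2\qquad\text{on }\mathcal B.
\end{equation}

\begin{lemma}\label{lem:centre}
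There is a unique subsonic arc $\Gamma_\infty$ that tends to $(w,x)=(k/n,\infty)$ as $\tau\to\infty$. It starts at $P_1$, and along it $w'<0$, $x'>0$, $h>0$ and $\alpha,d>0$. The corresponding flow is analytic at $r=0$, with $\rho,p>0$.
\end{lemma}

\begin{proof}
In the variables $(w,1/x)$, the field \eqref{ode} is analytic near $(k/n,0)$. This point is a saddle with eigenvalues $nv$ and $-B=-2v$. We take $\Gamma_\infty$ to be the branch of its stable manifold with $x>0$. Along it, $w$ is analytic in $1/x$, and $r\partial_r(1/x)=(2+O(1/x))/x$. Hence $w$ and $c^2=r^2v^2x$ are analytic in $r^2$, and $c(0)>0$. As $S$ is constant on arcs, the last claim follows.

If $\Gamma_\infty$ were ever outside $\mathcal A$, then by \eqref{noentry} $w$ would afterwards stay above a constant greater than $k/n$. So $\Gamma_\infty\subset\mathcal A$. This gives $w'<0$ and $w,\zeta>0$, and hence $\alpha,d>0$. Since $E>0$ means $k/n<1/\ga$, we have $h>0$ for large $\tau$. As $h'<0$ at any zero of $h$, we have $h>0$ throughout.

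On $\mathcal A$ we have $\ep/v^2<m$, so
\[
\partial_w\zeta=-\frac{nx-1-\ep/v^2}{x-1}\le-n.
\]
At a zero of $x'$ it follows that $(x'/x)'=-(b+(\ga+1)\partial_w\zeta)w'<0$. Then $x$ would decrease from that time on, which is false. So $x'>0$.

Traced backwards, $\Gamma_\infty$ is therefore monotone and converges. It does so in finite time, since $K'\ge B(w_1)>0$. The limit is a sonic point with $w\le w_1$ and $Z'\ge0$. By Lemma~\ref{lem:basic}(iv), it is $P_1$.
\end{proof}

Next we show that a jump locus meets $\Gamma_\infty$ at most once. We use the two monotone quantities of \cite[Section 4]{JLS}, but only where $w^\sharp\le w_1$. This removes any restriction on $\ga$.

\begin{lemma}\label{lem:mono}
A supersonic arc contains at most one point $P$ with $P^\sharp\in\Gamma_\infty$. If it contains one, then it does not tend to $P_1$.
\end{lemma}

\begin{proof}
We claim that $x'>0$ and $(v^\sharp)'>0$ at every supersonic point with $w^\sharp\le w_1$. Granting this, the condition $w^\sharp\le w_1$ persists once it holds, and from then on $w^\sharp$ and $x^\sharp$ both decrease strictly. On $\Gamma_\infty$, $w$ and $x$ vary in opposite directions, which proves the first assertion. The second follows because $w<w^\sharp$.

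To prove the claim, note that $w<w_1$, so $B>0$. If $w\ge0$, then $G\le0$ at both $x=0$ and $x=1$, and so $\zeta\le0$. If $w<0$, then
\[
G\le|w|(\la-nx)\le\la|w|(1-x),
\]
and so $(\ga+1)\zeta<b|w|<B$. In both cases $x'>0$. By \eqref{RH} and \eqref{ode},
\[
(\log v^\sharp)'=\zeta+\frac{2x'}{\ga-1+2x}=\frac{2xB+(\ga-1-2\ga x)\zeta}{\ga-1+2x}.
\]
This is positive if $\zeta\ge0$ or $2\ga x\ge\ga-1$.

It remains to treat $\zeta<0$ and $2\ga x<\ga-1$. The inequality $w^\sharp<2/(\ga+1)$ says that $(\ga-1)w/v<2x$. Hence
\[
(\ga-1-2\ga x)|\zeta|\le(\ga-1)|G|=(\ga-1)\Big[\frac wv(\la-w)+x(k-nw)\Big]\le x(B+2\ep).
\]
Also $v>\ga/(\ga+1)$ and $1-x>(\ga+1)/(2\ga)$. Therefore
\[
B>b(w^\sharp-w)=\frac{2bv(1-x)}{\ga+1}>\frac b{\ga+1}>\la>2\ep,
\]
and the numerator is again positive.
\end{proof}

For the rest of the section, fix an outer arc $\bar\Gamma$ with label $\bar z_0\ge0$ that tends to $P_1$. Followed by $\Gamma_\infty$, it is a completion. By Lemmas~\ref{lem:node} and~\ref{lem:centre}, the associated solution $(\bar\rho,\bar u,\bar p)$ is locally Lipschitz on $t>0$. It satisfies $\bar p=A\bar\rho^\ga>0$ for a constant $A$.

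\begin{lemma}\label{lem:rigid}
The arc $\bar\Gamma$ has no other completion. Consequently, no completion of any outer arc contains a point of $\bar\Gamma^\sharp$, and a completion that reaches $P_1$ continues along $\Gamma_\infty$.
\end{lemma}

\begin{proof}
Let $(\rho,u,p)$ be the solution given by a completion of $\bar\Gamma$. It equals $(\bar\rho,\bar u,\bar p)$ for small $\xi$. Since $S'\ge0$, we have $p\ge A\rho^\ga$. Set
\[
\bar\imath=\frac{\ga\bar p}{(\ga-1)\bar\rho},\qquad \Pi=\frac p{\ga-1}-\rho\bar\imath+\bar p,\qquad \mathcal R=\frac12\rho(u-\bar u)^2+\Pi.
\]
By convexity $\Pi\ge0$, with equality only if $(\rho,p)=(\bar\rho,\bar p)$. At each time, $\mathcal R$ has compact support.

Write $\mathcal R=e-\rho u\bar u+\rho(\frac12\bar u^2-\bar\imath)+\bar p$. Test the momentum and mass equations against the Lipschitz functions $\bar\bu$ and $\frac12\bar u^2-\bar\imath$. The reference flow satisfies
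\begin{gather*}
(\partial_t+\bar\bu\cdot\nabla)\bar\bu=-\nabla\bar\imath,\qquad
(\partial_t+\bar\bu\cdot\nabla)\bar\imath=-(\ga-1)\bar\imath\dv\bar\bu,\\
\partial_t\bar p+\dv(\bar p\bar\bu)=-(\ga-1)\bar p\dv\bar\bu.
\end{gather*}
Combining these with the energy equation, we obtain the relative energy identity
\[
\frac d{dt}\int\mathcal R=-\int\Big[\rho(u-\bar u)^2\,\partial_r\bar u+(\ga-1)\Pi\dv\bar\bu\Big].
\]
By scaling, $\int\mathcal R$ is a constant multiple of $t^{E/\la}$. At $t=1/\la$ this gives
\[
\int\Big[(E+2\bar\alpha)\,\tfrac12\rho(u-\bar u)^2+\big(E+(\ga-1)\bar d\big)\Pi\Big]=0.
\]
Both coefficients are positive a.e., by Lemmas~\ref{lem:expand} and~\ref{lem:centre}. So the two solutions coincide.

Now suppose that some completion contains $P^\sharp$, where $P\in\bar\Gamma$. Follow $\bar\Gamma$ up to $P$, jump to $P^\sharp$, and continue along a time translate of that completion. The result is a completion of $\bar\Gamma$ with a shock, which is impossible. The same gluing at $P_1$ proves the last assertion.
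\end{proof}

\begin{proposition}\label{prop:class}
Every completion of an outer arc with label $z_0<\bar z_0$ either passes through $P_1$ onto $\Gamma_\infty$, or jumps once onto $\Gamma_\infty$.
\end{proposition}

\begin{proof}
\underline{Step 1: before the jump.} The arc $\bar\Gamma$ joins two boundary points of the supersonic region and divides it into two components. Let $\mathcal U$ be the one that borders the sonic line along $w<w_1$. The given outer arc lies in $\mathcal U$. The connected set $\{w>\sup_{\bar\Gamma}w\}$ lies in the other component. By Lemma~\ref{lem:expand}, $B$ is therefore bounded below by a positive constant on $\mathcal U$.

If the completion stayed supersonic forever, then $K\to\infty$. Since $\ga q<v$, this would give $v\to\infty$, contradicting Lemma~\ref{lem:apriori}. So it either reaches the sonic line or jumps. In the first case it reaches $P_1$, by Lemma~\ref{lem:basic}(iv), and Lemma~\ref{lem:rigid} applies. We may thus assume that it jumps to a point of $\mathcal U^\sharp$.

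\underline{Step 2: confinement.} For fixed $v$, the function $h$ is affine in $x$ and positive at $x=1$. Hence $\mathcal O=\{x>1,\ h>0\}$ is simply connected. The curve $\bar\Gamma^\sharp$ lies in $\mathcal O$. It joins the boundary point $O^\sharp$, where $h=0$, to $P_1$, and so divides $\mathcal O$ into two components. Let $\mathcal V$ be the one that borders the sonic line along $w<w_1$. Then $\mathcal U^\sharp\subset\mathcal V$.

By Lemma~\ref{lem:rigid}, the completion cannot meet $\bar\Gamma^\sharp$. By Lemmas~\ref{lem:basic}(iv) and~\ref{lem:node}, it cannot return to the sonic line. So it is a subsonic arc in $\mathcal V$ for all later times.

Let $\bar v=\inf_{\bar\Gamma}v$. By Lemma~\ref{lem:expand}, $v_2<\bar v\le v_1$. We claim that
\begin{equation}\label{Vbounds}
v\ge\frac{\ga-1}{\ga+1}\,\bar v\qquad\text{and}\qquad v^\sharp\ge\bar v\qquad\text{on }\mathcal V.
\end{equation}
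Both inequalities hold on $\bar\Gamma^\sharp$, by \eqref{RH}. If one of them fails at a point of $\mathcal O$, it continues to fail as $x$ is decreased to $1$ with $v$ fixed. This segment avoids $\bar\Gamma^\sharp$ and ends on the sonic line at $w>w_1$. So the point is not in $\mathcal V$, and the claim follows.

\underline{Step 3: the end of the arc.} By \eqref{Bsharp} and \eqref{Vbounds}, the arc stays away from $\mathcal B$. By \eqref{noentry}, $w$ is eventually monotone. Its limit $w_\infty$ is finite by Lemma~\ref{lem:apriori}, and less than $1$ by \eqref{Vbounds}. Since $K'=b(w_*-w)$, the function $K$ is eventually monotone too. Hence $x$ has a limit in $[1,\infty]$.

If this limit were finite, then $w_\infty=w_*>w_1$ and $G=0$ at the limit point. That point would lie in $\mathcal B$, which is impossible. So $x\to\infty$. Then $w'\to(1-w_\infty)(nw_\infty-k)$, which forces $w_\infty=k/n$. By Lemma~\ref{lem:centre}, the arc is part of $\Gamma_\infty$.
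\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(i) Choose an early point $P_0$ of the outer arc, and apply Proposition~\ref{prop:shoot} with $L\to\infty$. By Lemma~\ref{lem:apriori}, on each bounded interval these orbits lie in a fixed compact set, and their pairs $(g,h)$ are uniformly Lipschitz. As in Step 3 of that proposition, a subsequence converges to an admissible orbit on $[0,\infty)$ with $h\ge0$. In fact $h>0$, since $h$ would decrease strictly near any zero. Joining this orbit to the part of the outer arc before $P_0$ gives a completion.

(ii) Existence follows from (i). If $z_0=\bar z_0$, uniqueness is Lemma~\ref{lem:rigid}. If $z_0<\bar z_0$, every completion has one of the two forms in Proposition~\ref{prop:class}. By Lemma~\ref{lem:mono}, these forms exclude each other, and the jump point is unique.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
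Everything except the last assertion follows from Theorem~\ref{thm:C}(i) and Proposition~\ref{prop:equiv}. Between consecutive sonic times there is at most one shock. So it suffices to show that sonic times do not accumulate.

By Lemma~\ref{lem:basic}(iv), the state at a sonic time is one of at most two zeros of $G(\cdot,1)$. If sonic times accumulate at $\tau_0$, then the state is the same at all those near $\tau_0$. Hence $B=K'=0$ at $\tau_0$, and so $G(2\la/b,1)=0$. For given $\la$, this equation determines $k$, and therefore $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $z_0$ be the label of the terminal datum. The reversed flow $(\rho,-u,p)(-t,r)$ is a shock-free self-similar entropy solution with label $-z_0$. At its centre $x\to\infty$, and the mass equation gives $w\to-\kappa/n=k/n$. Its inner part is thus $\Gamma_\infty$. Since it has only one sonic point, its outer arc tends to $P_1$.

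If $z_0\le0$, we apply Theorem~\ref{thm:C}(ii) with $\bar z_0=-z_0$. If $z_0>0$, Lemma~\ref{lem:reverse} allows us to apply it with $\bar z_0=z_0$. In both cases Proposition~\ref{prop:equiv} gives existence and uniqueness. The stated structure follows from Lemmas~\ref{lem:node} and~\ref{lem:centre}.

Finally, suppose that $n=2$ or $\ep\ge\frac{\ga-1}{2\ga}=\frac1{\ell+2}$. Lemma~\ref{lem:inflow} gives $-z_0>0$, that is, $u_*<0$. By the same lemma, the arc with label $z_0$ does not tend to $P_1$. So (S) holds.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:basic}}\label{app:A}

\emph{Proof of (i).} On an arc, \eqref{Z} expresses the state analytically through $(g,h)$, so \eqref{sys} is an analytic ODE. The definitions give $(\ga-1)(dh+w\,dg)=vq\,dK$. Expanding the right sides of \eqref{sys}, we find
\[
(\ga-1)(h'+wg')=vqB,\qquad g'-qB=vG.
\]
Hence $K'=B$ and $(1-x)v'=g'-qK'=vG$. The equation for $x$ follows from $x=\ga e^K/v^{\ga+1}$.

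\emph{Proof of (ii).} Let $s=1+g$. If both states with given $(g,h)$ lie in the quadrant, then \eqref{Z} gives $K=K_0-\operatorname{sgn}(\Delta)K_1$. Here $K_0$ is a smooth function of $(s,Z)$, and
\[
K_1=\operatorname{artanh}\frac{\sqrt Z}s-\ga\operatorname{artanh}\frac{\sqrt Z}{\ga s}.
\]
The function $K_1$ is positive for $Z>0$. It is $O(Z^{3/2})$ and is $C^1$ up to $Z=0$, where its gradient vanishes.

Near a time at which $Z>0$, the function $K$ takes values on at most two separated continuous branches, and the subsonic branch is the higher one. Thus $K'\ge B$ forbids a change from subsonic to supersonic. Conversely, at such times the sign condition and (i) give $K'\ge B$.

It remains to prove $K'\ge B$ near a sonic time of an admissible orbit. For $\delta>0$, the function $K_0-\operatorname{sgn}(\Delta)(K_1-\delta)_+$ is piecewise Lipschitz, with finitely many jumps, all of them upwards. Letting $\delta\to0$, we see that the distributional derivative of $K$ is at least $K_0'-\operatorname{sgn}(\Delta)K_1'$. By \eqref{sys} and the chain rule, this last expression is a continuous function of the state. It equals $B$ off the sonic line by (i), and hence everywhere.

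\emph{Proof of (iii).} The function $h=\frac12w^2+q(1-\ga w)/(\ga-1)$ is affine in $q$ and non-negative at $q=0$. At $q=v/\ga$,
\[
2\ga(\ga-1)h=\ga(\ga+1)w^2-2(\ga+1)w+2>0,
\]
since the discriminant is $4(1-\ga^2)<0$.

\emph{Proof of (iv).} On arcs, (i) gives $Z'=2v^2[(1+\ga x)G-x(1-x)B]$. At a sonic time the state is continuous, so $(g,h)$ is differentiable there. This formula and $K'=B$ then hold by continuity, as in (ii). At an interior sonic time $Z$ has a minimum, so $G=0$. \qed

\section{Quantitative properties}\label{app:B}

We prove \eqref{Q1}--\eqref{Q2}. On the sonic line,
\[
vG=-mw^2+(m-\ep+k)w-k.
\]
With $w=\ell z/(1+\ell z)$, the equation $G=0$ becomes $\ep=\Phi(z)$. The function $\Phi$ increases on $(0,\ell^{-1/2})$ and satisfies $\Phi(1/(\ell z))=\Phi(z)$. Moreover,
\[
\la_{\rm eye}=1+\Phi\big(\min\{n^{-1/2},\ell^{-1/2}\}\big).
\]
Thus \eqref{eye} gives two roots, with $z_1<\min\{n^{-1/2},\ell^{-1/2}\}$ and $z_2=1/(\ell z_1)$. It follows that
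\[
v_1=\frac1{1+\ell z_1},\qquad v_2=\frac{z_1}{1+z_1},\qquad \ep=mv_1v_2,\qquad k=mw_1w_2.
\]
In particular $k<nw_1$, and $\ep<mv_2<m/(\sqrt n+1)=\sqrt n-1$. Since $v_2<\frac12$,
\[
E=n-k-2\ep=1+m\big[v_1(1-2v_2)+v_2(1-v_1)\big]>1.
\]
Next, $w_*=\la\ell/(n+\ell)$. So $w_1<w_*$ is equivalent to $nz_1<1+mv_2$, that is, to $nz_1^2<1$. Finally, $w_*<2/(\ga+1)$ is equivalent to $\ep<m/(\ell+1)$, which holds because $\Phi(z)<m/(\ell+1)$ for all $z>0$.

\end{document}
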